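\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\val}{\operatorname{val}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{\LARGE{The $\ell_1$ distortion is hard to approximate}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that the least distortion of an
embedding of a finite metric space into $\ell_1$ cannot be
approximated in polynomial time within any constant factor,
assuming the Unique Games Conjecture and
$\mathrm{NP}\not\subseteq\mathrm{BPP}$. In fact, for all
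$\varepsilon>0$ and $D<\infty$ it is hard to tell spaces of
distortion at most $1+\varepsilon$ from spaces of distortion at
least $D$. The hard instances are built over the graphs of large
girth and bounded $\ell_1$ distortion constructed by
M.\,I.~Ostrovskii.
\medskip

\begin{definition}\label{D:c1}
Let $(X,d)$ be a finite metric space. Its {\it $\ell_1$
distortion} $c_1(X)$ is the least $D\ge1$ for which some map
$f:X\to\ell_1$ satisfies
\[d(x,y)\le\|f(x)-f(y)\|_1\le D\,d(x,y)\qquad\text{for all }x,y\in X.\]
We identify a pseudometric space with the metric space obtained by
merging points at distance $0$.
\end{definition}

Equivalently (see \cite{DL97}), $c_1(X)\le D$ if there is a family
of subsets $A\subseteq X$ with weights $w_A>0$ such that
\begin{equation}\label{E:cuts}
d(x,y)\le\sum_A w_A\,|\mathbf 1_A(x)-\mathbf 1_A(y)|\le D\,d(x,y)
\qquad\text{for all }x,y\in X.
\end{equation}

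The corresponding Euclidean distortion can be computed by
semidefinite programming \cite{LLR95}. For $\ell_1$, deciding
whether $c_1(X)=1$ is NP-complete \cite{Kar85}, \cite{AD91}. The
best known approximation factor for $n$-point spaces is
$O(\sqrt{\log n})$; it follows from \cite{CNR24}, which sharpened
\cite{ALN08}. This leaves a long-standing question: {\it can
$c_1(X)$ be computed in polynomial time up to a constant factor?}
See \cite{Lin02} and \cite{Mat10} for the background. We know of no
earlier result which excludes even a polynomial-time approximation
scheme.
\medskip

We show that the answer is negative in a strong form
(Theorem~\ref{T:main}): for all $\varepsilon>0$ and $D<\infty$,
distinguishing $c_1(X)\le1+\varepsilon$ from $c_1(X)\ge D$ is
NP-hard under randomized reductions. The result is conditional on
the Unique Games Conjecture of \cite{Kho02}. A proof of this
conjecture was recently announced in \cite{Ope26}; we use only its
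statement.
\medskip

The closest earlier results are those of \cite{CKKRS06} and
\cite{KV15}. They show, under the same conjecture, that the sparsest
cut problem has no constant-factor approximation. In those
reductions a solution of the unique game has to produce only one
good cut. We have to write down a metric, without knowing a
solution, in such a way that a solution reproduces {\it all} of its
distances. There are two obstacles. First, the graph of the game may
be an expander, which forces large distortion whether or not the
game is satisfiable. Second, distortion is a worst-case quantity,
and the few constraints violated by a solution may form a highly
unsatisfiable game on their own.
\medskip

We remove the second obstacle in Lemma~\ref{L:even}. To remove the
first one, we spread many copies of the game over a fixed graph
which embeds well into $\ell_1$, although all of its sets of small
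diameter expand. Such graphs are supplied by the main result of
\cite{Ost12}. It answers a question of \cite{LMN02} by means of the
graph lifts used in \cite{AGS12}, and we quote it in the form given
by its proof.

\begin{theorem}[\cite{Ost12}]\label{T:Ost}
There is an integer $c_0$ such that for every $g$ there are a finite
connected $3$-regular graph $K$ of girth at least $g$ and a map
$F=(F_1,\dots,F_M):V(K)\to\{0,1\}^M$ with
\[d_K(p,p')/c_0\le\|F(p)-F(p')\|_1\le d_K(p,p')
\qquad\text{for all }p,p'\in V(K).\]
\end{theorem}

Several other ingredients are borrowed. The use of Hamming cubes
indexed by labels, together with the influence argument of
\cite{KKL88}, comes from \cite{CKKRS06}, \cite{KN06}, and
\cite{KV15}. The pseudometric $\beta$ below is modelled on the wall
structures of wreath products in \cite{CSV12}. We also use the
correlated rounding of \cite{KT02} and a random sparsification in
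the spirit of \cite{Tre01}.

\begin{definition}\label{D:game}
A {\it game} $\cG$ with a finite alphabet $\Sigma$ is a finite
bipartite multigraph, with sides $U$ (left) and $V$ (right) and edge
set $E$, in which each edge $e$ carries a permutation $\pi_e$ of
$\Sigma$. We write $u(e)\in U$ and $v(e)\in V$ for the ends of $e$.
A {\it labeling} $\sigma:U\cup V\to\Sigma$ {\it satisfies} $e$ if
$\sigma(v(e))=\pi_e(\sigma(u(e)))$. The {\it value} $\val(\cG)$ is
the largest fraction of edges satisfied by one labeling.

The game is {\it $\eta$-evenly satisfiable} if there is a random
labeling $\sigma$ such that the label of each vertex is uniformly
distributed on $\Sigma$, and {\it each} edge is violated with
probability at most $\eta$.
\end{definition}

The Unique Games Conjecture says that for all $\eta,\delta>0$ there
is an alphabet for which it is NP-hard to distinguish
$\val(\cG)\ge1-\eta$ from $\val(\cG)\le\delta$. We need the
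following consequence, in which the size of the alphabet is under
control.

\begin{theorem}[\cite{KKMO07}, using \cite{MOO10}]\label{T:KKMO}
Assume the Unique Games Conjecture. For every $\gamma\in(0,1)$ there
is $q_0(\gamma)$ such that the following holds for each integer
$q\ge q_0(\gamma)$. For games with alphabet $\mathbb Z_q$ and
permutations of the form $\pi_e(a)=a+c_e$, it is NP-hard to
distinguish $\val\ge1-\gamma$ from $\val\le q^{-\gamma/3}$.
\end{theorem}

In \cite{KKMO07} this is proved for weighted systems of equations
$x_i-x_j=c$, with the bound $q^{-\gamma/2}$. The routine passage to
unweighted bipartite instances is absorbed by the change of the
exponent.
\medskip

We now describe the metric space associated with a game. Fix
$\varepsilon\in(0,1/2)$, a rational number $\alpha\in(0,1)$, and an
integer $r\ge1/(\varepsilon\alpha)$. Fix $K$ and $F$ as in
Theorem~\ref{T:Ost}, with girth at least $2c_0r$. An ordered pair
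$t=(t_1,t_2)$ of vertices of $K$ is called {\it far} if
$\|F(t_1)-F(t_2)\|_1\ge r$. Let $T$ be the set of far pairs. None of
these objects depends on the game.
\medskip

Let $\cG$ be a game whose graph has no parallel edges. A {\it
configuration} is a family $\omega=(\omega_t)_{t\in T}$ of edges of
$\cG$. For each $t=(t_1,t_2)\in T$ we say that $\omega$ {\it stores}
the right end $v(\omega_t)$ at the vertex $t_1$, and the left end
$u(\omega_t)$ at the vertex $t_2$. A {\it state} is a pair
$b=(p,\omega)$, where $p\in V(K)$ is its {\it position} and $\omega$
is a configuration. One may think of a walker on $K$ who can rewrite
only what is stored at the current position.

\begin{definition}\label{D:beta}
For states $b=(p,\omega)$ and $b'=(p',\omega')$, let
$S(b,b')\subseteq V(K)$ consist of $p$, $p'$, and all vertices at
which, for some $t$, the ends stored by $\omega$ and by $\omega'$
differ. Let $\beta(b,b')$ be the number of indices
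$i\in\{1,\dots,M\}$ for which $F_i$ is not constant on $S(b,b')$.
\end{definition}

\begin{observation}\label{O:beta}
{\rm (a)} There is a map $\Psi$ from the states to $\ell_1$ with
$\|\Psi(b)-\Psi(b')\|_1=\beta(b,b')$.

{\rm (b)} Let $b_j=(p_j,\omega^j)$, $0\le j\le n$, be states with
$\sum_{j=1}^n\beta(b_{j-1},b_j)<r$. Then for each $t\in T$ the edges
$\omega^0_t,\dots,\omega^n_t$ have a common left end or a common
right end.
\end{observation}

\begin{proof}
(a) For $b=(p,\omega)$ let $R_i(b)$ consist of the bit $F_i(p)$
together with everything that $\omega$ stores at the vertices $s$
with $F_i(s)\ne F_i(p)$. Then $R_i(b)=R_i(b')$ exactly when $F_i$ is
constant on $S(b,b')$. Thus $\beta$ counts the indices $i$ with
$R_i(b)\ne R_i(b')$. It is therefore a sum of $M$ pseudometrics with
values $0$ and $1$, and each of these embeds isometrically into
$\ell_1$.

(b) Consecutive sets $S(b_{j-1},b_j)$ and $S(b_j,b_{j+1})$ share the
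vertex $p_j$. Hence fewer than $r$ of the functions $F_i$ are
nonconstant on the union of all these sets. So the union misses
$t_1$ or $t_2$, and the end stored at that vertex never changes.
\end{proof}

Put $\Lambda=\Sigma^T$. At a state $(p,\omega)$, we think of
$a=(a_t)\in\Lambda$ as giving the label $a_t$ to $u(\omega_t)$ and
the label $\pi_{\omega_t}(a_t)$ to $v(\omega_t)$. If
$\beta(b,b')<r$, we define a permutation $\tau_{b,b'}$ of $\Lambda$
which keeps the labels of the common ends:
\[
(\tau_{b,b'}a)_t=
\begin{cases}
a_t&\text{if }u(\omega_t)=u(\omega'_t),\\
\pi_{\omega'_t}^{-1}\pi_{\omega_t}(a_t)&\text{if }v(\omega_t)=v(\omega'_t).
\end{cases}
\]
By Observation~\ref{O:beta}(b) at least one case applies. If both
apply, then $\omega_t=\omega'_t$, because there are no parallel
edges, and the two formulas agree. Note that
$\tau_{b',b}=\tau_{b,b'}^{-1}$.

\begin{definition}\label{D:X}
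Let $h(x,y)$ be the fraction of coordinates in which
$x,y\in\{0,1\}^\Lambda$ differ. Consider all pairs $(b,x)$, where
$b$ is a state and $x\in\{0,1\}^\Lambda$. Join each two of them by
an edge of length
\[
\lambda\big((b,x),(b',y)\big)=
\begin{cases}
\alpha\beta(b,b')+h(x,y\circ\tau_{b,b'})&\text{if }\beta(b,b')<r,\\
\alpha\beta(b,b')&\text{otherwise.}
\end{cases}
\]
We denote by $X(\cG)$ the resulting space with its shortest path
distance $d$.
\end{definition}

The space $X(\cG)$ has at most $|V(K)|\,|E|^{|T|}\,2^{|\Lambda|}$
points. If $K$, $\alpha$, $r$, and $\Sigma$ are fixed, it can be
computed from $\cG$ in polynomial time. These spaces are the hard
instances in our main result.

\begin{theorem}\label{T:main}
Assume the Unique Games Conjecture. For all $\varepsilon>0$ and
$D<\infty$ there is a randomized polynomial-time algorithm which
turns a $3$-CNF formula into a finite metric space $X$ so that, with
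probability at least $2/3$,
\begin{itemize}
\item $c_1(X)\le1+\varepsilon$ if the formula is satisfiable;
\item $c_1(X)\ge D$ if the formula is not satisfiable.
\end{itemize}
In particular, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no
polynomial-time algorithm approximates $c_1$ within a constant
factor.
\end{theorem}

We first estimate $c_1(X(\cG))$ from above and from below; this part
is unconditional. After that we produce games to which the estimates
apply.

\begin{lemma}\label{L:cube}
For every state $b$ and all $x,y\in\{0,1\}^\Lambda$ we have
$d\big((b,x),(b,y)\big)=h(x,y)$.
\end{lemma}

\begin{proof}
The direct edge has length $h(x,y)\le1$. Consider a path
$(b_j,x_j)$, $0\le j\le n$, from $(b,x)$ to $(b,y)$, of length less
than $1$. Then $\sum_j\beta(b_{j-1},b_j)<1/\alpha\le r$. Put
$\tau_0=\mathrm{id}$ and
$\tau_j=\tau_{b_{j-1},b_j}\circ\tau_{j-1}$. By
Observation~\ref{O:beta}(b), for each $t$ the same case of the
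definition of $\tau_{b,b'}$ applies along the whole path. The
composition therefore telescopes, and $\tau_n=\mathrm{id}$. So the
length of the path is at least
\[\sum_{j=1}^n h(x_{j-1}\circ\tau_{j-1},\,x_j\circ\tau_j)\ge h(x,y).\qedhere\]
\end{proof}

\begin{lemma}\label{L:upper}
If $\cG$ is $\eta$-evenly satisfiable and
$2\eta|T|\le\varepsilon\alpha$, then
\[c_1(X(\cG))\le\frac{1+\varepsilon}{1-\varepsilon}.\]
\end{lemma}

\begin{proof}
Let $\sigma_t$, $t\in T$, be independent copies of the random
labeling in Definition~\ref{D:game}, defined on a finite probability
space $\Omega$. For a state $b=(p,\omega)$ define a random element
$a(b)$ of $\Lambda$ by
\[
a(b)_t=
\begin{cases}
\sigma_t(u(\omega_t))&\text{if }p\ne t_2,\\
\pi_{\omega_t}^{-1}\big(\sigma_t(v(\omega_t))\big)&\text{if }p=t_2.
\end{cases}
\]
It is uniformly distributed on $\Lambda$. We claim that
\begin{equation}\label{E:transport}
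\Pr\big[a(b')\ne\tau_{b,b'}a(b)\big]\le\varepsilon\alpha\beta(b,b')
\qquad\text{whenever }\beta(b,b')<r.
\end{equation}

If $\sigma_t$ satisfies both $\omega_t$ and $\omega'_t$, then the
$t$-coordinates of $a(b')$ and $\tau_{b,b'}a(b)$ agree. So the
probability is at most $2\eta|T|\le\varepsilon\alpha$, which proves
\eqref{E:transport} if $\beta(b,b')\ge1$. If $\beta(b,b')=0$, then
$S(b,b')$ is a single vertex $p$, since $F$ is injective. For $t$
with $t_2\ne p$, the edges $\omega_t$ and $\omega'_t$ have the same
left end. For $t$ with $t_2=p$, they have the same right end. In
both cases the $t$-coordinates agree for every $\sigma_t$, and the
probability is $0$.

Let $f(b,x)\in L_1(\Omega)$ be the random bit $x(a(b))$, and put
\[\Phi(b,x)=\big(\alpha\Psi(b),\,f(b,x)\big)\in\ell_1\oplus_1L_1(\Omega).\]
This target space is isometric to $\ell_1$. Consider two points
$(b,x)$ and $(b',y)$, and let $\lambda$ be the length of the edge
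between them. Suppose that $\beta(b,b')<r$. Since $a(b)$ is uniform,
\eqref{E:transport} gives
\[\Big|\,\|f(b,x)-f(b',y)\|_1-h(x,y\circ\tau_{b,b'})\Big|
\le\varepsilon\alpha\beta(b,b')\le\varepsilon\lambda.\]
If $\beta(b,b')\ge r$, then $\lambda\ge\alpha r\ge1/\varepsilon$,
and so $\|f(b,x)-f(b',y)\|_1\le1\le\varepsilon\lambda$. In both
cases
\[(1-\varepsilon)\lambda\le\|\Phi(b,x)-\Phi(b',y)\|_1\le(1+\varepsilon)\lambda.\]
The left inequality remains true with $d$ in place of $\lambda$
because $d\le\lambda$. So does the right one, by summation along a
shortest path.
\end{proof}

For the lower estimate we need one property of $K$ and one property
of Boolean functions.

\begin{lemma}\label{L:girth}
Every function $\zeta:V(K)\to[0,\infty)$ satisfies
\[\sum_{p\in V(K)}\zeta(p)\le\sum_{pp'\in E(K)}|\zeta(p)-\zeta(p')|
+|V(K)|\sum_{t\in T}\min\{\zeta(t_1),\zeta(t_2)\}.\]
\end{lemma}

\begin{proof}
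By integration over level sets we may assume that $\zeta$ is the
indicator of a set $S$. If $S$ contains a far pair, the inequality
is obvious. Otherwise $S$ spans no cycle. Indeed, by the girth
assumption any $c_0r$ consecutive edges of a cycle form a shortest
path, and the ends of this path form a far pair. Thus $S$ spans at
most $|S|$ edges, and at least $3|S|-2|S|=|S|$ edges leave $S$.
\end{proof}

We equip $\{0,1\}^\Lambda$ with the uniform probability measure and
denote the Fourier--Walsh coefficients of a real function $\varphi$
on it by $\widehat\varphi(S)$, $S\subseteq\Lambda$. For
$a\in\Lambda$ put
\[J_a(\varphi)=\Big(\sum_{S\ni a}3^{-|S|}\,\widehat\varphi(S)^2\Big)^{1/2}.\]
Each $J_a$ is a seminorm, and $|S|3^{-|S|}\le1$. Hence
\begin{equation}\label{E:J}
\sum_aJ_a(\varphi)^2\le\Var\varphi,\qquad
\sum_a\big(J_a(\varphi)-J_a(\varphi')\big)^2\le\|\varphi-\varphi'\|_2^2.
\end{equation}
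If $\varphi$ is $\{0,1\}$-valued, let $I_a(\varphi)$ be the
probability that flipping the coordinate $a$ changes the value of
$\varphi$, and put
\[\Inf\varphi=\sum_aI_a(\varphi)=4\sum_S|S|\,\widehat\varphi(S)^2.\]
The next lemma is a version of the theorem of \cite{KKL88}. For
$D\ge1$ we write
\begin{equation}\label{E:theta}
\theta=\theta(D)=\tfrac12\,\big(8D\cdot3^{2D}\big)^{-3/2}.
\end{equation}

\begin{lemma}\label{L:KKL}
If $\varphi:\{0,1\}^\Lambda\to\{0,1\}$ is not constant and
$\Inf\varphi\le8D\Var\varphi$, then $\max_aJ_a(\varphi)\ge2\theta$.
\end{lemma}

\begin{proof}
The numbers $\widehat\varphi(S)^2/\Var\varphi$, $S\ne\emptyset$,
form a probability distribution under which $|S|$ has mean at most
$2D$. By Jensen's inequality,
\[\sum_aJ_a(\varphi)^2\ge\sum_{S\ne\emptyset}3^{-|S|}\,\widehat\varphi(S)^2
\ge3^{-2D}\Var\varphi.\]
Let $\varphi_a$ be the part of the Fourier expansion of $\varphi$
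formed by the sets containing $a$. Its absolute value is $1/2$ on a
set of measure $I_a(\varphi)$, and $0$ elsewhere. The
$(4/3,2)$-hypercontractive inequality \cite[Chapter 9]{ODo14} gives
$J_a(\varphi)\le\|\varphi_a\|_{4/3}$, so that
$J_a(\varphi)^{4/3}\le I_a(\varphi)$. Therefore
\[\sum_aJ_a(\varphi)^2\le\big(\max_aJ_a(\varphi)\big)^{2/3}\cdot8D\Var\varphi.\]
It remains to compare the two estimates.
\end{proof}

\begin{lemma}\label{L:lower}
Let $D\ge1$ and $\theta=\theta(D)$. If
\[D\sqrt\alpha\le\frac{\theta^2}{12}\qquad\text{and}\qquad
\val(\cG)\le\frac{16\,\theta^8}{D\,|T|},\]
then $c_1(X(\cG))>D$.
\end{lemma}

\begin{proof}
Assume the contrary, and take sets $A$ and weights $w_A$ as in
\eqref{E:cuts}. For a state $b$ put
$\varphi_{A,b}(x)=\mathbf 1_A(b,x)$. We apply \eqref{E:cuts} and
Lemma~\ref{L:cube} to two independent random points of the cube,
whose mean distance is $1/2$, and also to the edges of the cube,
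whose length is $1/|\Lambda|$. This gives, for every $b$,
\begin{equation}\label{E:VarInf}
\frac14\le\sum_Aw_A\Var\varphi_{A,b}\le\frac D4,\qquad
\sum_Aw_A\Inf\varphi_{A,b}\le D.
\end{equation}
Define a vector $z_b$, with coordinates indexed by the pairs
$(A,a)$, by
\[z_b(A,a)=\sqrt{w_A}\;\max\{J_a(\varphi_{A,b})-\theta,\,0\}.\]

By \eqref{E:VarInf}, the sets $A$ with
$\Inf\varphi_{A,b}>8D\Var\varphi_{A,b}$ contribute at most $1/8$ to
$\sum_Aw_A\Var\varphi_{A,b}$. Since each variance is at most $1/4$,
the sets $A$ for which Lemma~\ref{L:KKL} applies to $\varphi_{A,b}$
have total weight at least $1/2$. Together with \eqref{E:J} and
\eqref{E:VarInf}, this shows that
\begin{equation}\label{E:norm}
\theta^2/2\le\|z_b\|_2^2\le D/4.
\end{equation}

Let $pp'$ be an edge of $K$, and let $b=(p,\omega)$,
$b'=(p',\omega)$. Then $\beta(b,b')=1$ and $\tau_{b,b'}$ is the
identity, so $d((b,x),(b',x))\le\alpha$ for all $x$. By \eqref{E:J}
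and \eqref{E:cuts} we get $\|z_b-z_{b'}\|_2^2\le D\alpha$. Hence
\begin{equation}\label{E:edge}
\sum_{A,a}\big|z_b(A,a)^2-z_{b'}(A,a)^2\big|
\le\|z_b-z_{b'}\|_2\,\|z_b+z_{b'}\|_2\le D\sqrt\alpha.
\end{equation}

Now fix $\omega$. Apply Lemma~\ref{L:girth} to each of the functions
$p\mapsto z_{(p,\omega)}(A,a)^2$, add the results, and divide by
$|V(K)|$. Using \eqref{E:norm}, \eqref{E:edge}, and
$|E(K)|=\frac32|V(K)|$, we obtain
\begin{equation}\label{E:main}
\frac{\theta^2}2\le\frac32D\sqrt\alpha+\sum_{t\in T}O_t(\omega),
\end{equation}
where
\[O_t(\omega)=\sum_{A,a}\min\big\{z_{(t_1,\omega)}(A,a)^2,\,z_{(t_2,\omega)}(A,a)^2\big\}.\]
We are going to show that, for a uniformly random configuration,
\begin{equation}\label{E:overlap}
\mathbb E_\omega\,O_t(\omega)\le\frac{D}{128\,\theta^6}\,\val(\cG)
\qquad\text{for each }t\in T.
\end{equation}
This will finish the proof, because the mean of the right-hand side
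of \eqref{E:main} will be at most $\theta^2/8+\theta^2/8$.
\medskip

Put $L_A(b)=\{a\in\Lambda:J_a(\varphi_{A,b})>\theta\}$. By
\eqref{E:J} and \eqref{E:VarInf},
\begin{equation}\label{E:lists}
|L_A(b)|\le\frac1{4\theta^2},\qquad
\sum_{A:\,L_A(b)\ne\emptyset}w_A\le\frac D{4\theta^2}.
\end{equation}
Also $z_b(A,a)^2\le w_A/4$, and $z_b(A,a)=0$ unless $a\in L_A(b)$.

Fix $t$ and all entries of $\omega$ other than $\omega_t$, and let
$e=\omega_t$ vary. Denote by $\widetilde\pi_e$ the permutation of
$\Lambda$ which applies $\pi_e$ to the coordinate $t$ and keeps the
other coordinates.

Suppose that we replace $e$ by an edge $e'$ with the same left end.
This changes only what is stored at $t_1$. The two states $b,b'$
with position $t_1$ satisfy $\beta(b,b')=0$ and
$\tau_{b,b'}=\mathrm{id}$. Hence $(b,x)$ and $(b',x)$ are the same
point of $X(\cG)$ for every $x$. So the set $L_A(t_1,\omega)$
depends only on $u(e)$, and we denote it by $L_A(u(e))$.

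Suppose instead that $e'$ has the same right end as $e$. Then the
two states $b,b'$ with position $t_2$ satisfy $\beta(b,b')=0$ and
$\tau_{b,b'}=\widetilde\pi_{e'}^{-1}\widetilde\pi_e$. The points
$(b,y\circ\tau_{b,b'})$ and $(b',y)$ coincide for every $y$, so
$L_A(b')=\tau_{b,b'}L_A(b)$. Thus the set
$\widetilde\pi_eL_A(t_2,\omega)$ depends only on $v(e)$, and we
denote it by $L_A(v(e))$. In this notation
\begin{equation}\label{E:Ot}
O_t(\omega)\le\frac14\sum_Aw_A\,\big|\widetilde\pi_eL_A(u(e))\cap L_A(v(e))\big|.
\end{equation}

We use these sets to label $\cG$ at random. Assign to the sets $A$
independent exponential random variables with rates $w_A$. Each
vertex $s$ of $\cG$ selects, among the sets $A$ with
$L_A(s)\ne\emptyset$, the one whose variable is the smallest. It
then picks a uniformly random $a\in L_A(s)$, independently of the
other vertices, and takes the label $a_t$. A vertex which has
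nothing to select is labeled arbitrarily.

Let $e$ be an edge, and suppose that $L_A(u(e))$ and $L_A(v(e))$ are
both nonempty. By \eqref{E:lists}, both ends of $e$ select $A$ with
probability at least $2\theta^2w_A/D$. Given this, they pick any
prescribed pair of elements with probability at least $16\theta^4$.
If the pair has the form $(a,\widetilde\pi_ea)$, then $e$ is
satisfied. By \eqref{E:Ot}, the edge $e$ is therefore satisfied with
probability at least $128\,\theta^6O_t(\omega)/D$. The mean of this
probability over $e$ is at most $\val(\cG)$. Averaging over the
other entries of $\omega$, we get \eqref{E:overlap}.
\end{proof}

It remains to pass from games of value close to $1$ to evenly
satisfiable games. The idea is to make the violated edges so rare
that their neighborhoods form a forest, and then to relabel this
forest.

\begin{lemma}\label{L:even}
Assume the Unique Games Conjecture. For all $\eta,\delta\in(0,1)$
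there are an alphabet $\Sigma$ and a randomized polynomial-time
algorithm with the following property. It turns a $3$-CNF formula
into a game with alphabet $\Sigma$ and without parallel edges which,
with probability at least $2/3$, is $\eta$-evenly satisfiable if the
formula is satisfiable, and has value at most $\delta$ otherwise.
\end{lemma}

\begin{proof}
We start with the constants. Fix a rational number $\gamma$ with
$0<\gamma\le\min\{\eta,\delta\}/8$, an integer $m\ge2/\eta$, and an
integer $l_0$ with $(1-\gamma)^{l_0}\le\gamma$. Put $l=l_0+2m$. For
a positive integer $k$, let $q$ be the least integer with $q\ge
q_0(\gamma)$ and $kq^{-\gamma/3}\le\delta/8$, and put
\[\Sigma=\{1,\dots,k\}\times\mathbb Z_q,\qquad
\Delta=\big\lceil8(2\ln|\Sigma|+1)/\delta^2\big\rceil,\qquad
\kappa=e^{-2\gamma^2k}.\]
As $k\to\infty$, the number $q$ grows polynomially in $k$, and so
$\Delta=O(\log k)$. We may therefore fix $k$ so that
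\begin{equation}\label{E:kappa}
\kappa\le\Delta^{-10(l+m)}.
\end{equation}

Using Theorem~\ref{T:KKMO}, we turn the formula into a game $\cG_0$
over $\mathbb Z_q$, with sides $U_0,V_0$ and $n$ edges. Its value is
at least $1-\gamma$ if the formula is satisfiable, and at most
$q^{-\gamma/3}$ otherwise. By repeating all edges equally often we
can make $n$ as large as we wish. Below, ``with high probability''
means with probability tending to $1$ as $n\to\infty$.
\medskip

{\it Construction.} Each side of the new game has $N=n^{2k}$
vertices. Every left vertex has a {\it type}
$(u_1,\dots,u_k)\in U_0^k$, and this type is given to exactly
$n^k\prod_j\deg u_j$ vertices. Right vertices have types in $V_0^k$,
assigned in the same way.

A {\it sample} is a random edge generated as follows. Independently
for $j=1,\dots,k$, pick a uniformly random edge $e_j$ of $\cG_0$ and
put $u_j=u(e_j)$. With probability $1-\gamma$ put $v_j=v(e_j)$. With
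probability $\gamma$ declare the coordinate $j$ to be {\it reset},
and let $v_j$ be the right end of an independent uniformly random
edge. Join a uniformly random left vertex of type $(u_j)$ to a
uniformly random right vertex of type $(v_j)$, and give this edge
the permutation $(j,a)\mapsto(j,a+c_{e_j})$. Each end of a sample is
uniformly distributed on its side.

Draw $\Delta N$ independent samples, and put
$g=\lfloor\log N/(4\log\Delta)\rfloor$. Delete every edge which lies
on a cycle of length at most $g$, two parallel edges being a cycle
of length $2$. The result is the game $\cG$.
\medskip

To count subgraphs we use the following {\it walk}: from a vertex,
draw a sample conditioned on containing this vertex, and move to its
other end. The walk can also be indexed by a rooted tree, with
independent steps to the children of each vertex. A given sample
contains a given vertex with probability $1/N$. Hence, for a rooted
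tree with $w$ edges,
\begin{itemize}
\item[$(*)$] the expected number of its copies formed by $w$
distinct samples and having a given property is at most
$2N\Delta^w$ times the probability of this property for the
tree-indexed walk started at a uniformly random vertex.
\end{itemize}
A step of the walk lands at a given vertex with probability at most
$n^{-k}=N^{-1/2}$. Applying $(*)$ to a path which is required to
close up, we see that the expected number of cycles of length $i$ is
at most $2N^{1/2}\Delta^i$. Since $\Delta^g\le N^{1/4}$, the
expected number of deleted edges is at most $2g^2N^{3/4}$. With high
probability, fewer than half of the samples are deleted.
\medskip

{\it Case 1: the formula is not satisfiable.} Fix a labeling of the
$2N$ vertices and consider one sample. If it is satisfied, the
labels of its ends have the same first component $j$. The resets are
independent of the left end. So the coordinate named by the label of
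the left end is reset with probability $\gamma$.

For a fixed $j$, consider the event that both labels have first
component $j$, that $j$ is not reset, and that the sample is
satisfied. We may generate the ends of the sample by choosing in
advance one random vertex of each type. Condition on these choices,
on the coordinates other than $j$, and on $j$ not being reset. Then
the second components of the labels define a labeling of $\cG_0$,
and the event implies that this labeling satisfies $e_j$. So the
event has probability at most $\val(\cG_0)$.

Altogether, the sample is satisfied with probability at most
$\gamma+k\val(\cG_0)\le\delta/4$. By Hoeffding's inequality, the
labeling satisfies more than a $\delta/2$ fraction of the samples
with probability at most
\[\exp(-\Delta N\delta^2/8)\le e^{-N}|\Sigma|^{-2N}.\]
Taking the union over all labelings and allowing for the deleted
edges, we get $\val(\cG)\le\delta$ with high probability.
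\medskip

{\it Case 2: the formula is satisfiable.} Before drawing the
samples, fix a labeling $\sigma_0$ of $\cG_0$ which violates at most
$\gamma n$ edges. Call a coordinate $j$ of a sample {\it spoiled} if
it is reset or if $\sigma_0$ violates $e_j$. Call the sample {\it
bad} if more than $4\gamma k$ of its coordinates are spoiled. We
claim that
\begin{itemize}
\item[$(**)$] whatever the starting vertex of the walk is, a step
which is preceded by at least $l_0$ steps is bad with probability at
most $\kappa$.
\end{itemize}

Indeed, the $k$ coordinates of the type evolve independently. In
either direction of the walk, a coordinate is reset with probability
$\gamma$, whatever its current entry is. After a reset its entry is
distributed as the appropriate end of a uniformly random edge of
$\cG_0$, and later steps preserve this property. Consequently, in
the step under consideration each coordinate is spoiled with
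probability at most $(1-\gamma)^{l_0}+2\gamma\le3\gamma$. Now $(**)$
follows from Hoeffding's inequality.

Let $Z_i$ be the set of vertices of $\cG$ within distance $i$ of an
end of a bad edge of $\cG$. We show that, with high probability,
$Z_{m-1}$ spans a forest. Put $s=\lfloor g/(l+m)\rfloor$ and suppose
that $Z_{m-1}$ spans a cycle. The cycle is longer than $g$, so it
contains a path $x_0x_1\dots x_{sl}$. For $i=1,\dots,s$ choose a
path of length at most $m$ which starts at $x_{il}$ and whose last
edge $f_i$ is bad. The union of all these paths is connected and has
at most $s(l+m)\le g$ edges, so it is a tree. Root it at $x_0$. Then
both ends of $f_i$ have depths in the interval $[il-m,\,il+m]$.

Consider any rooted tree with marked edges $f_1,\dots,f_s$
satisfying this condition on depths, and expose the tree-indexed
walk level by level. The levels up to $(i-1)l+m$ determine whether
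$f_1,\dots,f_{i-1}$ are bad, and at least $l-2m=l_0$ further steps
precede $f_i$. By $(**)$, all marked edges are bad with probability
at most $\kappa^s$. There are at most $8^{g+1}$ rooted trees with at
most $g$ edges and a marked set of edges. For large $n$ we have
$s\ge\log N/(5(l+m)\log\Delta)$, and so $\kappa^s\le N^{-2}$ by
\eqref{E:kappa}. Since $\Delta\ge8$, it follows from $(*)$ that
$Z_{m-1}$ spans a cycle with probability at most
\[2N\cdot8^{g+1}\Delta^g\cdot N^{-2}\le16N^{-1/2}.\]

Suppose now that $Z_{m-1}$ spans a forest. Choose
$j\in\{1,\dots,k\}$, $z\in\mathbb Z_q$, and $i\in\{0,\dots,m-1\}$
uniformly and independently. To a vertex outside $Z_i$, of type
$(w_1,\dots,w_k)$, give the label $(j,\sigma_0(w_j)+z)$. On each
component of the forest spanned by $Z_i$, give one vertex an
independent uniformly random label, and extend it so that all edges
of the component are satisfied.

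For every value of $i$, all labels are uniformly distributed on
$\Sigma$. An edge with both ends in $Z_i$ is satisfied, and this
covers all bad edges. A given edge has exactly one end in $Z_i$ for
at most one value of $i$. An edge with no end in $Z_i$ is not bad,
and it can be violated only if its coordinate $j$ is spoiled. Hence
each edge is violated with probability at most $1/m+4\gamma\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume that $D\ge1$. It is enough to get the bound
$(1+\varepsilon)/(1-\varepsilon)$ in the satisfiable case, for an
arbitrary $\varepsilon\in(0,1/2)$. We choose the constants in the
following order. Define $\theta$ by \eqref{E:theta}, and take a
rational $\alpha\in(0,1)$ with $D\sqrt\alpha\le\theta^2/12$. Take an
integer $r\ge1/(\varepsilon\alpha)$ and a graph $K$ of girth at
least $2c_0r$ as in Theorem~\ref{T:Ost}. This determines $T$.
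Finally, put
\[\eta=\frac{\varepsilon\alpha}{2|T|},\qquad
\delta=\frac{16\,\theta^8}{D\,|T|},\]
and let $\Sigma$ be the alphabet given by Lemma~\ref{L:even}. None
of these choices depends on the input.

Given a formula, the algorithm constructs the game $\cG$ of
Lemma~\ref{L:even} and outputs $X(\cG)$. This takes polynomial time.
With probability at least $2/3$, Lemma~\ref{L:upper} applies if the
formula is satisfiable, and Lemma~\ref{L:lower} applies if it is
not.

A polynomial-time algorithm which approximates $c_1$ within a factor
$C$ would distinguish $c_1(X)\le2$ from $c_1(X)\ge3C^2$. It would
therefore place $3$-SAT in BPP.
\end{proof}

\begin{remark}[The role of the graph $K$]
The proof uses two competing properties of $K$. Its embedding into
$\ell_1$ makes $\beta$ an $\ell_1$ pseudometric, so the states cost
no distortion by themselves. Lemma~\ref{L:girth} prevents an
embedding from switching to new labels often enough to escape the
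constraints. This lemma is a finite form of the theorem of
\cite{Wil11} that graphs of large girth fail property A. Thus the
hardness of $c_1$ rests on the existence of spaces which embed into
$\ell_1$ and fail property A. Bounded degree is a convenience here.
Hamming cubes of large dimension, which underlie the examples of
\cite{Now07}, could also be used, with the edge-isoperimetric
inequality replacing the girth.
\end{remark}

\begin{remark}[What remains open]
In the spaces $X(\cG)$ all nonzero distances lie between
$\min\{\alpha,1/|\Lambda|\}$ and $\alpha M+1$. So
Theorem~\ref{T:main} holds already for spaces whose aspect ratio is
bounded in terms of $\varepsilon$ and $D$. The reduction uses
randomness only in Lemma~\ref{L:even}, and we do not know how to
remove it. We also do not determine the best approximation factor
for $n$-point spaces. Under the assumptions of the theorem it is
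unbounded, and by \cite{CNR24} it is $O(\sqrt{\log n})$.
\end{remark}

\end{document}
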